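\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{df}{Definition}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\un}{\mathrm{un}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\UU}{\mathrm{U}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\St}{\mathrm{St}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
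\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spec}{Spec}

\title{\bf Level-Raising for Algebraic Modular Forms\\ without Residual Hypotheses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\pi$ be an automorphic representation of a reductive group $G$ which is compact at infinity, and let $w\nmid\ell$ be a place where $\pi_w$ is unramified and congruent to the trivial representation modulo $\lambda|\ell$. A theorem of Sorensen gives a congruent $\tilde\pi$ with additional parahoric fixed vectors at $w$, but in rank greater than one it does not show that $\tilde\pi_w$ is ramified. For the unitary group of a definite hermitian space of any dimension, and $w$ split, we prove that $\tilde\pi_w$ can be taken to be a twist of the Steinberg representation. Nothing is assumed about $\ell$ or about the residual Galois representation. The level changes only at $w$ and $\ell$, and in neat level the change at $\ell$ can be traded for a change of weight. For arbitrary $G$ we prove that every $\pi$ with $\pi_w$ unramified and non-generic is congruent to a $\tilde\pi$ with $\tilde\pi_w$ generic, Iwahori-spherical and ramified. This second result needs no congruence condition at $w$.
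\end{abstract}

\section*{Introduction}

Let $F$ be a totally real field with adeles $\A$. Let $G$ be a connected reductive $F$-group which is compact at infinity, in the sense that $G_\infty\cap G(\A)^1$ is compact. Our aim is to sharpen the following theorem of Sorensen \cite{So1}, which carries the congruences of Ribet \cite{Rib} and Taylor \cite{Tay} over to such groups.

\begin{thm}[Sorensen]\label{sor}
Assume that $G^{\rm der}$ is simple and simply connected. Let $\pi$ be an automorphic representation which is trivial at infinity and not congruent to a character modulo $\lambda|\ell$. Let $K_w\subset G_w$ be hyperspecial, let $K_w'$ be an adjacent maximal compact subgroup, and assume that $J_w=K_w\cap K_w'$ has index prime to $\ell$ in $K_w'$. If $\pi_w$ is unramified and $\pi_w\equiv\one\pmod\lambda$, then some $\tilde\pi\equiv\pi\pmod\lambda$, trivial at infinity, satisfies
$$\tilde\pi_w^{J_w}\neq\tilde\pi_w^{K_w}+\tilde\pi_w^{K_w'}.$$
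\end{thm}

Flicker \cite{Fli} extended this to all weights and weakened the condition on $\ell$. In rank one the conclusion is that $\tilde\pi_w$ is Steinberg, as in \cite{Clo}, \cite{Bel} and \cite{BG}. In higher rank the conclusion holds for every irreducible unramified principal series, so the level need not have gone up at all. One would like $\tilde\pi_w$ to be Steinberg in every rank.

We fix some notation. Choose an isomorphism $\bar\Q_\ell\simeq\C$. Let $\OO=\bar\Z_\ell$, with maximal ideal $\lambda$ and residue field $\F$, and put $G_\ell=G(F\otimes\Q_\ell)$. A \emph{weight} is an irreducible algebraic representation $\xi$ of ${\rm Res}_{F/\Q}G$, and $\pi$ has weight $\xi$ if $\pi_\infty\simeq\xi^\vee$. Throughout, $w\nmid\ell$ is a finite place and
$$K=K_\ell K_wK^{\ell,w}=K_wK^w\subset G(\A^\infty)$$
is a compact open subgroup with $K_w$ hyperspecial. Let $I_w\subset K_w$ be an Iwahori subgroup. Let $\T^w$ and $\T_w$ be the centers of the Hecke algebras over $\Z_\ell$ of $(G(\A^{\infty,\ell,w}),K^{\ell,w})$ and of $(G_w,I_w)$.

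\begin{df}
We write $\tilde\pi\equiv\pi\pmod\lambda$ if both representations have nonzero $I_wK^{\ell,w}$-fixed vectors, on which $\T^w\otimes\T_w$ acts by congruent characters. Congruence of local components at $w$ is defined likewise, using $\T_w$. We call $\pi$ abelian modulo $\lambda$ if it is congruent to a one-dimensional automorphic representation.
\end{df}

Thus congruent representations have the same level away from $\ell$ and $w$. Their Satake parameters are congruent at $w$ and at every $v\nmid\ell$ where $K$ is hyperspecial.

\begin{df}
$K$ is $\ell$-neat if none of the groups $G(F)\cap gG_wK^wg^{-1}$, for $g\in G(\A^\infty)$, has an element of order $\ell$.
\end{df}

This holds if $K_\ell$ is torsion-free. It also holds under the hypothesis on $K$ in \cite{So1}, that $\ell\nmid|K_v|$ for two places $v$, and hence for all $K$ once $\ell$ is large. Here is our main result.

\begin{thm}\label{main}
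Let $E/F$ be a CM extension, and let $G$ be the unitary group of a totally definite hermitian space of dimension $n\geq2$ over $E$. Suppose that $w$ splits in $E$. Let $\pi$ be an automorphic representation of weight $\xi$ with $\pi^K\neq0$ and
$$\pi_w\equiv\one\pmod\lambda.$$
Then there is an automorphic representation $\tilde\pi$ of weight $\xi$ such that
\begin{itemize}
\item $\tilde\pi_w$ is an unramified twist of the Steinberg representation of $\GL_n(F_w)$,
\item $\tilde\pi\equiv\pi\pmod\lambda$.
\end{itemize}
If $K$ is $\ell$-neat, the level at $\ell$ can be kept in each of the following ways.
\begin{itemize}
\item[(a)] If $K_\ell$ is a pro-$\ell$ group and $\pi$ is non-abelian modulo $\lambda$, we may take $\tilde\pi^{K^w}\neq0$.
\item[(b)] Let $\xi_N$ be obtained from $\xi$ by adding $N$ times the sum of the positive roots to the highest weight. For any $K_\ell$ and all large $N$, there is a $\tilde\pi$ of weight $\xi_N$ with the two properties above and $\tilde\pi^{K^w}\neq0$.
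\end{itemize}
\end{thm}

The prime $\ell$ is arbitrary. It may be $2$, and it may divide the order of $\GL_n$ over the residue field at $w$. The residual Galois representation may be a sum of characters. For general groups we prove the following.

\begin{thm}\label{general}
Let $G$ be any connected reductive $F$-group which is compact at infinity, and let $\pi$ be an automorphic representation of weight $\xi$ with $\pi^K\neq0$.
\begin{itemize}
\item[(a)] There is a $\pi'\equiv\pi\pmod\lambda$ of trivial weight such that $\pi'_w$ is an irreducible unramified principal series.
\item[(b)] If $\pi_w$ is not generic, there is a $\tilde\pi\equiv\pi\pmod\lambda$ of weight $\xi$ such that $\tilde\pi_w$ is generic and has no nonzero vector fixed by a hyperspecial subgroup. If $K$ is $\ell$-neat and $K_\ell$ is pro-$\ell$, we may take $\tilde\pi^{K^w}\neq0$.
\end{itemize}
\end{thm}

Generic means having a Whittaker model for some nondegenerate character. In rank at least two, part (a) already gives the conclusion of Theorem \ref{sor} without its hypotheses on $\pi_w$, on $\ell$, or on being non-abelian. Part (b) gives ramification in the non-generic case, which is the case of interest in the higher rank applications of \cite{So1}.

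Steinberg level-raising at split places of unitary groups has been studied intensively, always under further hypotheses. Gee \cite{Gee} deduces it from automorphy lifting when the residual representation has large image. Thorne \cite{Th1} and Yang \cite{Yan} use the cohomology of Shimura varieties, and need $\ell$ to be banal at $w$ together with further local or global conditions. The case of reducible residual representations is the one needed for symmetric power functoriality. There Anastassiades and Thorne \cite{AT} join two Steinberg blocks of equal size after a base change, Newton and Thorne \cite{NT} treat particular endoscopic representations, and Thorne \cite{Th2} raises the level of ordinary representations at a place above $\ell$. Towards Theorem \ref{general}(b), ramified congruent forms were found for certain non-tempered $\pi$ on $\UU(3)$ by Bella\"\i che \cite{Bel}, and for Saito--Kurokawa forms by Sorensen \cite{So2}. Boyer \cite{Boy} obtains congruences between degenerate and non-degenerate representations on groups of Kottwitz--Harris--Taylor type, also by increasing the level at $\ell$.

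Our results fall short of the ideal statement in two ways. We do not reach the Steinberg representation for general $G$. And when $K_\ell$ is not pro-$\ell$ we do not keep the weight and $K_\ell$ simultaneously, as the refined form of Theorem \ref{sor} and several of the works just cited do.

The proof of Theorem \ref{main} uses neither Galois representations nor the Ihara lemma conjectured in \cite{CHT}. We count mod $\ell$ forms in a tower of levels at $\ell$, whose $m$th layer has volume proportional to $\ell^{md}$. The Steinberg condition consists of $n-1$ equations in the Jacquet module, and we impose them one at a time. Each equation divides the number of solutions by at most $O(\ell^m)$. On the other hand, we show that at each stage this number is an Euler characteristic $c\,\ell^{md}$, up to an error $O(\ell^{m(d-2)})$. So $c$ can never drop to zero. The error bound is the main lemma, and we prove it by restricting to smaller unitary groups and using their centers.

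Several ingredients are borrowed. Bounding multiplicities by means of Iwasawa modules is the method of Calegari and Emerton \cite{CE}. Resolving by orbits whose stabilizers have infinite center is a technique from the theory of $L^2$-Betti numbers \cite{CG}, \cite{ABFG}. The Bernstein--Zelevinsky filtration is used as in the study of branching laws \cite{ChS}. Complexes on the building already appear in level-raising in \cite{Th2}.

\section{The Abstract Setup: Iwasawa Modules}

\subsection{Characteristic Varieties}

Let $U$ be a uniform pro-$\ell$ group of dimension $d$. Put
$$U_m=U^{\ell^m},\qquad\Lambda_m=\F[U/U_m],\qquad\Lambda=\Lambda_U=\varprojlim\Lambda_m.$$
We filter these rings by the powers of the augmentation ideal $\mathfrak a$. Then $S=\gr\Lambda$ is the symmetric algebra of $(U/U_1)\otimes\F$, and $\gr\Lambda_m=S/(X_1^{\ell^m},\dots,X_d^{\ell^m})$ for any basis $X_i$ of the linear forms \cite[Chapter 7]{DDMS}. Hence $\Lambda$ is a noetherian domain, and it has a skew field of fractions $D_U$.

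For a finitely generated left $\Lambda$-module $N$, let $\Ch(N)\subset\Spec S$ be the support of $\gr N$. It does not depend on the good filtration used, and $\Ch(N)=\Ch(N')\cup\Ch(N/N')$ for any submodule $N'$ \cite{LvO}.

Call a closed subgroup $H\subset U$ \emph{saturated} if it is uniform and $H/H^\ell\to U/U^\ell$ is injective. In that case $S_H=\gr\Lambda_H$ is the subalgebra of $S$ generated by $H/H^\ell$. Since $S$ is free over $S_H$, the ring $\Lambda$ is flat over $\Lambda_H$.

\begin{df}
Let $H$ be saturated. A $\Lambda$-module is $H$-thin if, for each finitely generated submodule $N$, some nonzero element of $S_H$ vanishes on $\Ch(N)$.
\end{df}

\begin{lem}\label{thin}
The $H$-thin modules are closed under subquotients, extensions and direct sums. If $N$ is a $\Lambda_H$-module with $D_H\otimes_{\Lambda_H}N=0$, then $\Lambda\otimes_{\Lambda_H}N$ is $H$-thin.
\end{lem}

\begin{proof}
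The first claim holds because $\Lambda$ is noetherian and $S_H$ is a domain. For the second, $\Lambda\otimes_{\Lambda_H}N$ is a quotient of a direct sum of modules $\Lambda/\Lambda a$ with $0\neq a\in\Lambda_H$. The symbol of $a$ is a nonzero element of $S_H$ which vanishes on $\Ch(\Lambda/\Lambda a)$.
\end{proof}

\subsection{Two Estimates}

All implied constants in this paper are independent of $m$.

\begin{lem}\label{growth}
If $N$ is finitely generated and $\dim\Ch(N)\leq s$, then $\dim_\F\Tor_i^\Lambda(\Lambda_m,N)=O(\ell^{ms})$ for each $i$.
\end{lem}

\begin{proof}
Lift a graded free resolution of $\gr N$ to a filtered free resolution of $N$. This bounds the dimension in question by that of $\Tor_i^S(\gr\Lambda_m,\gr N)$, which is the Koszul homology of $X_1^{\ell^m},\dots,X_d^{\ell^m}$ on $\gr N$. As $\F$ is infinite, we can choose the $X_i$ so that $\gr N$ is finite over $S'=\F[X_1,\dots,X_s]$. Adding one element to a sequence at most doubles the total dimension of its Koszul homology. So it suffices to bound
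$$\dim\Tor_*^{S'}\big(S'/(X_1^{\ell^m},\dots,X_s^{\ell^m}),\gr N\big).$$
The first argument has length $\ell^{ms}$, so this is at most $\ell^{ms}\dim\Tor^{S'}_*(\F,\gr N)$.
\end{proof}

\begin{lem}\label{nil}
Let $x$ be an endomorphism of a $\Lambda_m$-module $N$. If $x$ kills $N^U$, then $x^{d\ell^m}=0$.
\end{lem}

\begin{proof}
If $\mathfrak a^jf=0$, then $\mathfrak a^{j-1}f\subset N^U$, and so $\mathfrak a^{j-1}xf=0$. Moreover $\mathfrak a^{d\ell^m}=0$ in $\Lambda_m$.
\end{proof}

\section{Algebraic Modular Forms and Their Multiplicities}

\subsection{Counting Functions}

In this section and the next, $G$ is arbitrary. Let $K'_\ell\subset K_\ell$ be open. Let $\sigma$ be a continuous representation of $K'_\ell$ on a finite free module over $\OO$ or $\F$, defined over a finite extension of $\Z_\ell$ or $\F_\ell$. For $J=K'_\ell J_wK^{\ell,w}$, with $J_w\subset G_w$ compact open, put
$$\cA(J,\sigma)=\{f:G(F)\backslash G(\A^\infty)\to\sigma\ :\ f(gk)=k_\ell^{-1}f(g)\text{ for }k\in J\}.$$
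For a weight $\xi$ we also write $\xi$ for a $K_\ell$-stable lattice in it. Then, by \cite{Gro},
\begin{equation}\label{decomp}
\cA(J,\xi)\otimes_\OO\C\simeq\bigoplus_{\pi'\text{ of weight }\xi}m(\pi')\,(\pi'^\infty)^J,
\end{equation}
compatibly with the Hecke operators away from $\ell$.

Take a finite direct sum of such spaces, for various $J_w$, and a commutative ring acting on it through Hecke operators away from $\ell$. The sum decomposes according to the reductions modulo $\lambda$ of the eigenvalues. The rank of the summand belonging to a fixed residual character is a function of $(K'_\ell,\sigma)$. By a \emph{counting function} we mean a $\Z$-linear combination of such ranks.

\begin{lem}\label{count}
Let $K$ be $\ell$-neat and let $\nu$ be a counting function. Then $\nu(K'_\ell,\sigma)$ is additive in $\sigma$, is unchanged by reducing $\sigma$ modulo $\lambda$, and equals $\nu(K_\ell,\Ind_{K'_\ell}^{K_\ell}\sigma)$. In particular, if $K_\ell$ is pro-$\ell$, then
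$$\nu(K'_\ell,\sigma)=[K_\ell:K'_\ell]\cdot\rk\sigma\cdot\nu(K_\ell,\F).$$
\end{lem}

\begin{proof}
The space $\cA(J,\sigma)$ is a finite sum of the invariants of $\sigma$ under finite groups of order prime to $\ell$. So it is exact in $\sigma$ and commutes with reduction, and the same is true of its functorial summands. The third assertion is Shapiro's lemma. Finally, the only irreducible representation of a pro-$\ell$ group over $\F$ is the trivial one.
\end{proof}

\subsection{The Principal Series Have Density One}

The next lemma is a standard case of limit multiplicities. Let $K_{\ell,m}$ be a decreasing sequence of open normal subgroups of $K_\ell$ with trivial intersection. Let $X_m=G(F)\backslash G(\A^\infty)/K_{\ell,m}K_wK^{\ell,w}$.

\begin{lem}\label{limit}
In the space of complex functions on $X_m$, the $\pi'$ for which $\pi'_w$ is not an irreducible unramified principal series contribute a subspace of dimension $o([K_\ell:K_{\ell,m}])$.
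\end{lem}

\begin{proof}
Unramified principal series are irreducible on a nonempty Zariski open set of characters. So there is a nonzero $\phi$ in the spherical Hecke algebra whose Satake transform $\hat\phi$ vanishes at all the reducible ones. It suffices to bound the kernel of the self-adjoint operator $\theta=\phi^*\star\phi$.

Give $K_w$ volume one. For fixed $j$ and large $m$, only the identity of $G(F)$ contributes to the trace of $\theta^j$ on the functions on $X_m$. Indeed, if we fix representatives for $G(F)\backslash G(\A^\infty)/K$, only finitely many elements contribute at level $K$, and each nontrivial one drops out for large $m$ by normality. So this trace is $|X_m|\,\theta^j(1)$. The operators $\theta$ are uniformly bounded. Hence their normalized eigenvalue distributions converge weakly to the image under $|\hat\phi|^2$ of the spherical Plancherel measure. By Macdonald's formula (see \cite[Proposition 3.3]{ST}), the Plancherel measure is absolutely continuous on the torus of unitary unramified characters, on which $\hat\phi\neq0$ almost everywhere. So the limit has no atom at $0$, and $\dim\ker\theta=o(|X_m|)$.
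\end{proof}

\section{Parahoric Level Structure for Arbitrary Groups}

\subsection{The Steinberg Type}

Let $\tau$ be an admissible complex representation of $G_w$, and let $K_w'\supset I_w$ be hyperspecial. Let $s(\tau,K_w')$ be the multiplicity in $\tau$ of the Steinberg representation of the reductive quotient of $K_w'$. By Curtis's formula for the Steinberg character,
\begin{equation}\label{curtis}
s(\tau,K_w')=\sum_{I_w\subset J\subset K_w'}(-1)^{\rk J}\dim\tau^J,
\end{equation}
where $J$ runs over parahoric subgroups and $\rk J$ is the number of simple reflections in $J$. For split groups the following is contained in \cite{BM}.

\begin{lem}\label{generic}
If $\tau$ is irreducible and $s(\tau,K_w')>0$, then $\tau$ is generic.
\end{lem}

\begin{proof}
Use the reductive model over $\OO_{F_w}$ defined by $K_w'$. Let $B=TN$ be a Borel subgroup of it, and let $\kappa$ be the residue field. Choose a nondegenerate character $\psi$ of $N(F_w)$ whose restriction to $N(\OO_{F_w})$ comes from a nondegenerate character of $N(\kappa)$. Being Iwahori-spherical, $\tau$ embeds in an unramified principal series $\Pi$.

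The invariants of $\Pi$ under the first congruence subgroup form the representation $\Ind_{B(\kappa)}^{G(\kappa)}\one$. Its $\psi$-eigenspace for $N(\kappa)$ is spanned by one function $f$, supported on the big cell. The representations induced from the trivial character of a larger parabolic have no $\psi$-eigenvector. So by Curtis's formula $f$ lies in the Steinberg constituent. This constituent occurs once in $\Pi$, and hence $f\in\tau$. As a function on $G_w$, $f$ is supported on $B(F_w)w_0N(\OO_{F_w})$. The Whittaker functional of $\Pi$ therefore takes on it the value $\int f(w_0x)\psi(x)^{-1}dx\neq0$; see \cite[\S1--2]{CS}.
\end{proof}

\subsection{Proof of Theorem \ref{general}}

After shrinking $K_\ell$ we may assume that it is pro-$\ell$ and that $K$ is $\ell$-neat. For a parahoric $J\supset I_w$, the ring $\T_w$ maps to the center of the integral Hecke algebra of $J$ by convolution with the idempotent of $J$. Let $\phi$ be an integral combination of the functions $\tau\mapsto\dim\tau^J$. By \eqref{decomp} there is a counting function $\nu_\phi$ with
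\begin{equation}\label{nuphi}
\nu_\phi(K'_\ell,\xi')=\sum_{\pi'\equiv\pi\text{ of weight }\xi'}m(\pi')\,\dim(\pi'^{\infty,w})^{K'_\ell K^{\ell,w}}\,\phi(\pi'_w)
\end{equation}
for every weight $\xi'$.

For (a), take $\phi(\tau)=\dim\tau^{K_w}$. Then $\nu_\phi(K_\ell,\xi)>0$. By Lemma \ref{count}, $\nu_\phi(K_{\ell,m},\one)$ is a positive constant times $[K_\ell:K_{\ell,m}]$. Now apply Lemma \ref{limit}.

For (b), let $T$ be the torus of a Borel subgroup of $G$ over $F_w$. Let $\Omega$ be the cokernel of $T(F_w)\to T^{\rm ad}(F_w)$, a finite abelian group. For $t\in\Omega$, choose a $G_w$-conjugate $K_t\supset I_w$ of $tK_wt^{-1}$. Every hyperspecial subgroup is $G_w$-conjugate to some $K_t$. By \eqref{curtis} we may take
$$\phi(\tau)=\sum_{t\in\Omega}\big(s(\tau,K_t)-\dim\tau^{K_t}\big).$$
An unramified principal series contains the trivial and the Steinberg representation of each $K_t$ exactly once, and conjugation by $\Omega$ permutes its constituents. So for a constituent $\tau$, each of the sets
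$$\{t:s(\tau,K_t)=1\},\qquad\{t:\tau^{K_t}\neq0\}$$
is either empty or a coset of the stabilizer of $\tau$ in $\Omega$, and $\phi(\tau)$ is the difference of their sizes. With Lemma \ref{generic}, this has three consequences:
\begin{itemize}
\item if $\phi(\tau)>0$, then $\tau$ is generic and has no nonzero hyperspecial fixed vector,
\item if $\phi(\tau)<0$, then $\tau$ is spherical for some $K_t$ and is not a full principal series,
\item $\phi(\pi_w)<0$.
\end{itemize}
Since $|\phi|\leq|\Omega|$, the second point and Lemma \ref{limit}, applied to each $K_t$, give
$$\nu_\phi(K_{\ell,m},\one)\geq-o([K_\ell:K_{\ell,m}]).$$
By Lemma \ref{count} we get $\nu_\phi(K_\ell,\F)\geq0$, and then $\nu_\phi(K_\ell,\xi)\geq0$. In the sum \eqref{nuphi} for $(K_\ell,\xi)$ the term of $\pi$ is negative. So the term of some $\tilde\pi$ is positive, and this $\tilde\pi$ is as required. \qed

\section{Unitary Groups and the Concrete Setup}

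\subsection{The Tower}

From now until the end of Section 6, $G=\UU(W)$ and $w$ are as in Theorem \ref{main}. We identify $G_w$ with $\GL_n(F_w)$, and we let $p\neq\ell$ be the residue characteristic of $w$.

The Lie algebra $\mathfrak g$ of $G_\ell$ consists of the skew-hermitian endomorphisms of $W\otimes\Q_\ell$. It has dimension $d=n^2[F:\Q]$ over $\Q_\ell$. An element $X\in\mathfrak g$ is determined by the alternating form
$$b_X(x,y)={\rm Tr}_{E/\Q}\langle Xx,y\rangle.$$
Fix a $\Z_\ell$-lattice $W_0\subset W\otimes\Q_\ell$, and let $\fL\subset\mathfrak g$ be the lattice of all $X$ with $b_X(W_0,W_0)\subset\Z_\ell$. By construction, $\fL\otimes\F$ is a subspace of the alternating forms on $W_0\otimes\F$.

For large $a$, the set $U=\exp(\ell^a\fL)$ is a uniform open subgroup of $K_\ell$ \cite[Chapter 9]{DDMS}. We apply Section 1 to this group. The linear forms in $S$ are identified with $\fL\otimes\F$. For a subspace $W'\subset W$, we embed $\UU(W')$ in $G$ by letting it act trivially on $W'^\perp$; note that every subspace of $W$ is nondegenerate. The intersection of $U$ with $\UU(W')_\ell$ or $\SU(W')_\ell$ is the exponential of the intersection of $\ell^a\fL$ with the corresponding Lie algebra, so it is saturated. In particular, the stabilizer $H_e\subset U$ of a vector $e\in W$ is saturated. The linear forms in $S_{H_e}$ are $\fL_e\otimes\F$, where $\fL_e=\{X\in\fL:Xe=0\}$.

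Our basic objects are the admissible representations of $G_w$
$$A_m=C^\infty\big(G(F)\backslash G(\A^\infty)/U_mK^{\ell,w},\F\big).$$
Choose representatives $g_j$ for the finite set $G(F)\backslash G(\A^\infty)/G_wUK^{\ell,w}$. By weak approximation we may take them trivial at $\ell$, and also at $w$. Put $\Gamma_j=G(F)\cap g_jG_wUK^{\ell,w}g_j^{-1}$. Each $\Gamma_j$ embeds in $U$, so it is torsion-free, and it is a cocompact lattice in $G_w$. We have
\begin{equation}\label{tower}
A_m=\bigoplus_jC^\infty\big(\Gamma_j\backslash(G_w\times U/U_m),\F\big).
\end{equation}
For compact open $J\subset G_w$, and hence for any compact $J$, the group $J\times U/U_m$ acts freely on the spaces in \eqref{tower}. Integration against an $\F$-valued Haar measure shows that $A_m$ is its own contragredient.

\subsection{Smooth Representations in Characteristic $\ell$}

Representations of $p$-adic groups will be smooth and over $\F$, and their cohomology and Ext groups are taken in the smooth category. Parabolic induction $\Ind_P$ is unnormalized. We use the following facts, valid for any reductive group over $F_w$; see \cite{Dat} and \cite[Corollaries 1.3--1.5]{DHKM}.
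\begin{itemize}
\item $\Ind_P$ preserves finite generation. It has an exact right adjoint $R_P$, which is an unramified twist of the Jacquet functor of the opposite parabolic $\bar P$.
\item $R_P$ preserves admissibility, and $(R_PV)^\vee$ is an unramified twist of $R_{\bar P}(V^\vee)$.
\item Subrepresentations of finitely generated representations are finitely generated.
\end{itemize}
By the last point, a finitely generated $V$ has a resolution by finite sums of representations compactly induced from the trivial character of open pro-$p$ subgroups. Hence:
\begin{equation}\label{fp}
\text{over a torsion-free cocompact lattice, $V$ has a resolution by free modules of finite rank.}
\end{equation}
We write $\times$ for induction from block upper triangular subgroups of general linear groups.

\begin{df}
Let $k\geq1$. A representation of $\GL_r(F_w)$ has width $\geq k$ if it has a finite filtration with quotients of the form $\Pi_1\times\chi\times\Pi_2$. Here $\chi$ is an unramified character of some $\GL_{k'}(F_w)$ with $k'\geq k$, and the $\Pi_i$ are arbitrary representations of general linear groups, possibly of size zero.
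\end{df}

\begin{lem}\label{width}
If $V$ has width $\geq k$ and $k\geq2$, its restriction to $\GL_{r-1}(F_w)$ has width $\geq k-1$.
\end{lem}

\begin{proof}
We use the derivatives of \cite[\S3--4]{BZ}; see \cite[III.1]{Vig} for coefficients in $\F$. Unramified twists play no role, and we ignore them. The restriction of $V$ has a finite filtration with quotients $V^{(i)}\times\mathcal G_{i-1}$ for $1\leq i\leq r$, where $\mathcal G_{i-1}$ is the Gelfand--Graev representation of $\GL_{i-1}(F_w)$. We may assume that $V=\Pi_1\times\chi\times\Pi_2$. By the Leibniz rule, $V^{(i)}$ is filtered by the $\Pi_1^{(a)}\times\chi^{(b)}\times\Pi_2^{(c)}$ with $a+b+c=i$. Finally $\chi^{(0)}=\chi$, the derivative $\chi^{(1)}$ is an unramified character of $\GL_{k'-1}(F_w)$, and $\chi^{(b)}=0$ for $b\geq2$.
\end{proof}

\subsection{Two Complexes}

Say that a parabolic subgroup $P\subset G_w$ has \emph{type $k$} if its Levi subgroup is $M\simeq\GL_k(F_w)\times(F_w^\times)^{n-k}$. The block $\GL_k$ may be in any position. Let $M^0\subset M$ be the subgroup on which every block has unit determinant. The reduced building $\cB$ of $M$ is contractible of dimension $k-1$, and a closed chamber is a fundamental domain for $M^0$. For a face $\tau$ of this chamber, let $J_\tau\subset M^0$ be its stabilizer.

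Let $C_\bullet(\cB)$ and $C_c^\bullet(\cB)$ be the oriented chains and the finitely supported cochains of $\cB$. For a representation $V$ of $M$ put
$$\mathcal C^\bullet(V)=\Hom_{M^0}(C_\bullet(\cB),V),\qquad\mathcal C_\bullet(V)=\Hom_{M^0}(C_c^\bullet(\cB),V).$$
Both complexes have $\bigoplus_{\dim\tau=i}V^{J_\tau}$ in degree $i$. The differentials are signed sums of inclusions in the first, and of traces in the second. The abelian group $M/M^0$ acts on both.

Let $\St_M$ be the quotient of the space of locally constant functions on the flag variety of $M$ by the sum of the subspaces coming from the other partial flag varieties. By Borel and Serre \cite{BS} we have $H_c^{k-1}(\cB)\simeq\St_M$. Therefore
\begin{equation}\label{top}
H_{k-1}(\mathcal C_\bullet(V))=\Hom_{M^0}(\St_M,V).
\end{equation}

\begin{lem}\label{complex}
Let $P$ have type $k$.
\begin{itemize}
\item[(a)] The terms of $\mathcal C^\bullet(R_PA_m)$ and $\mathcal C_\bullet(R_PA_m)$ are finite free $\Lambda_m$-modules. Their $U$-invariants are the corresponding terms for $m=0$.
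\item[(b)] $H^i(\mathcal C^\bullet(R_PA_m))=H^i(M^0,R_PA_m)$.
\item[(c)] $H_i(\mathcal C_\bullet(R_PA_m))$ is dual to $H^i(M^0,R_{\bar P}A_m)$.
\end{itemize}
\end{lem}

\begin{proof}
Put $V=R_PA_m$. Let $J\subset M^0$ be compact open, and let $J'\subset J$ be open, normal and pro-$p$. We claim that $V^{J'}$ is projective over $\F[J/J'\times U/U_m]$. The module $A_m^{J'}$ is free, since the action in \eqref{tower} is free. Write the unipotent radical of $\bar P$ as an increasing union of pro-$p$ groups $N_i$ normalized by $J$. Then $V$ is the direct limit of the coinvariants $(A_m)_{N_i}$, and each of these is a direct summand of $A_m$ as a representation of $J\times U/U_m$. Over a finite-dimensional algebra a direct limit of projective modules is projective. This proves the claim.

It follows that $V^J$ is free over the local ring $\Lambda_m$, of finite rank by admissibility. Also $V^U=R_P(A_m^U)=R_PA_0$ by exactness. This is (a). The claim gives $H^i(J,V)=0$ for $i>0$. Since $C_\bullet(\cB)$ resolves the trivial representation by sums of the $\F[M^0/J_\tau]$, we get (b).

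Fix an $\F$-valued Haar measure on $M$. By the claim, integration over $J$ is an isomorphism $V_J\to V^J$. These isomorphisms turn the projections between coinvariants into the traces between invariants. As $(V_J)^*=(V^\vee)^J$, the dual of $\mathcal C_\bullet(V)$ is $\mathcal C^\bullet(V^\vee)$. On $M^0$ we have $V^\vee\simeq R_{\bar P}A_m$. So (c) follows from (b) for $\bar P$.
\end{proof}

\section{Applying the Abstract Theory}

In this section $\Gamma$ is one of the groups $\Gamma_j$. It acts on representations of $G_w$ through $\Gamma\subset G_w$, and on the right of $\Lambda$ through $\Gamma\subset U$. We write $\Tor^\Gamma$ for Tor over $\F[\Gamma]$. Thus $\Tor_i^\Gamma(\Lambda,V)$ is a left $\Lambda$-module.

\subsection{The Center of a Smaller Unitary Group}

\begin{lem}\label{center}
Let $e\in W$, let $W'\subset e^\perp$ have dimension $r\geq1$, and put $\Delta=\Gamma\cap\UU(W')$. Let $V$ be a representation of $\UU(W')_w\simeq\GL_r(F_w)$ of width $\geq1$. Then $\Tor_i^\Delta(\Lambda,V)$ is $H_e$-thin for all $i$.
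\end{lem}

\begin{proof}
Put $H=H_e$ and $D=D_H$, and note that $\Delta\subset H$. Both $\Lambda$ and $D$ are flat over $\Lambda_H$. So by Lemma \ref{thin} it suffices to prove that $\Tor_*^\Delta(D,V)=0$. By d\'evissage and passage to direct limits, we may assume that $V=\Pi_1\times\chi\times\Pi_2$ with $\Pi_1$ and $\Pi_2$ finitely generated.

First, $V$ is finitely generated over $\SL_r(F_w)$. Indeed, let $L$ be the inducing Levi subgroup. It is the product of $L\cap\SL_r$ and its middle block, and this block acts by scalars. So the inducing representation is finitely generated over $L\cap\SL_r$, and $V|_{\SL_r}$ is parabolically induced from it.

Now put $\Delta'=\Gamma\cap\SU(W')$, $H'=U\cap\SU(W')_\ell$ and $D'=D_{H'}\subset D$. The group $\Delta'$ is a torsion-free cocompact lattice in $\SL_r(F_w)$. By \eqref{fp}, the spaces
$$N_i=\Tor_i^{\Delta'}(D',V)$$
are finite-dimensional over $D'$.

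The center of $\UU(W')$ is an anisotropic torus which is noncompact at $w$, because $w$ splits. So $\Delta$ contains an element $z$ which acts on $W'$ by a scalar of infinite order. It centralizes $H'$, and hence $D'$. The cosets $H'z^j$ have distinct determinants, so the sum of the $\Lambda_{H'}z^j$ in $\Lambda_H$ is direct. Clearing denominators, we see that $D'[z]\subset D$ is a polynomial ring in a central variable.

The action of $z$ on $V$ induces a $D'$-linear automorphism of $N_i$, say with matrix $\Phi$. The element $z$ then acts on
$$\Tor_i^{\Delta'}(D,V)=D\otimes_{D'}N_i,$$
viewed as a space of row vectors, by right multiplication by $z^{-1}\Phi$. The matrix $z-\Phi$ is injective on row vectors over $D'[z]$, as one sees from leading coefficients. So it is invertible over the skew field of fractions of $D'[z]$, and therefore over $D$. Hence $\langle z\rangle$ has no homology with coefficients in $\Tor_i^{\Delta'}(D,V)$. The Hochschild--Serre spectral sequence gives $\Tor_*^{\Delta'\times\langle z\rangle}(D,V)=0$. Since $\Delta'\times\langle z\rangle$ is normal in $\Delta$, a second application finishes the proof.
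\end{proof}

\subsection{Codimension Three}

\begin{prop}\label{three}
Let $V$ be a finitely generated representation of $G_w$ of width $\geq k$. Then
$$\dim\Ext^i_{G_w}(V,A_m)=O(\ell^{m(d-3)})\qquad\text{for }i\leq k-2.$$
\end{prop}

\begin{proof}
Let $i\leq k-2$ and put $N=\Tor_i^\Gamma(\Lambda,V)$. This is finitely generated by \eqref{fp}.

\emph{Step 1: $N$ is $H_e$-thin for every nonzero $e\in W$.} Let $\Xi=\Gamma e$ be the orbit of $e$. The standard complex $\F[\Xi^{s+1}]$, $s\geq0$, is a resolution of $\F$. Tensoring it with $V$ and using Shapiro's lemma, we get a spectral sequence of $\Lambda$-modules
$$E^1_{s,t}=\bigoplus_{(e_0,\dots,e_s)\in\Gamma\backslash\Xi^{s+1}}\Tor_t^{\Gamma\cap\UU(W')}(\Lambda,V)\ \Longrightarrow\ \Tor^\Gamma_{s+t}(\Lambda,V),$$
where $W'=\langle e_0,\dots,e_s\rangle^\perp$. We choose the representatives with $e_0=e$. If $s\leq k-2$, then $W'$ has codimension at most $k-1$. The subgroup $\UU(W')_w$ is conjugate to a standard $\GL_r(F_w)$, so by Lemma \ref{width} the restriction of $V$ to it has width $\geq1$. By Lemma \ref{center}, $E^1_{s,t}$ is $H_e$-thin for $s\leq k-2$. Only these terms contribute to $N$, and Lemma \ref{thin} applies.

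\emph{Step 2: $\dim\Ch(N)\leq d-3$.} Suppose that $Y$ is an irreducible component of $\Ch(N)$ of codimension at most two. Take a smooth closed point $y\in Y$. Choose a plane $C\subset\fL\otimes\F$ containing all the linear forms which vanish on the tangent space $T_yY$. By Step 1, the projection $Y\to\Spec S_{H_e}$ is not dominant, so its differential at $y$ is not surjective. Therefore $C$ contains a nonzero element of $\fL_e\otimes\F$.

View a basis $b_1,b_2$ of $C$ as linear maps from $W_0\otimes\F$ to its dual. Every nonzero $x\in W_0/\ell W_0$ lifts to some $e\in W\cap W_0$, and the elements of $\fL_e\otimes\F$ kill $x$. So
$$b_1(x)\wedge b_2(x)=0$$
for all $x\in W_0/\ell W_0$. The left side is homogeneous quadratic in $x$, and it vanishes on a basis and on the sums of two basis vectors. Hence it vanishes on all of $W_0\otimes\F$. So $b_2(x)=c(x)b_1(x)$ wherever $b_1(x)\neq0$. If $b_1(x)$ and $b_1(x')$ are independent, then $c(x)=c(x+x')=c(x')$. Now $b_1$ is a nonzero alternating form, so its rank is at least two. It follows that $c$ is constant. Then $b_2=cb_1$, a contradiction.

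\emph{Step 3.} Apply Step 2 and Lemma \ref{growth} to the spectral sequence
$$\Tor_s^\Lambda(\Lambda_m,\Tor_t^\Gamma(\Lambda,V))\ \Longrightarrow\ \Tor_{s+t}^\Gamma(\Lambda_m,V).$$
This gives $\dim\Tor_i^\Gamma(\Lambda_m,V)=O(\ell^{m(d-3)})$ for $i\leq k-2$. By \eqref{tower}, $A_m$ is the sum of the representations smoothly induced from the $\Gamma_j$-modules $\Lambda_m^*$. Hence
$$\Ext^i_{G_w}(V,A_m)=\bigoplus_j\Ext^i_{\Gamma_j}(V,\Lambda_m^*)=\bigoplus_j\Tor_i^{\Gamma_j}(\Lambda_m,V)^*.\qedhere$$
\end{proof}

\subsection{The Main Lemma}

\begin{lem}\label{mainlemma}
Let $P$ have type $k$, with Levi subgroup $M$. Then
$$\dim H^i(M^0,R_PA_m)=O(\ell^{m(d-2)})\qquad\text{for }i\leq k-2.$$
\end{lem}

\begin{proof}
Choose $\omega$ in the block $\GL_k(F_w)$ with determinant a uniformizer, and put $M'=M^0\langle\omega\rangle$. For $c\in\F^\times$, let $\chi_c$ be the character of $M'/M^0$ with $\chi_c(\omega)=c$. Write $\ind$ for compact induction. The representation
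$$V_c=\Ind_P(\ind_{M'}^M\chi_c)$$
is finitely generated and has width $\geq k$. Since all the functors involved are exact, adjunction gives
$$\Ext^i_{G_w}(V_c,A_m)=\Ext^i_{M'}(\chi_c,R_PA_m).$$
As $M'/M^0\simeq\Z$, this space surjects onto the kernel of $\omega-c$ on $H^i(M^0,R_PA_m)$. By Proposition \ref{three}, that kernel has dimension $O(\ell^{m(d-3)})$ for each fixed $c$.

Let $Q(X)=\prod_j(X-c_j)$ be the characteristic polynomial of $\omega$ on $\mathcal C^i(R_PA_0)$. By Lemmas \ref{nil} and \ref{complex}, the operator $Q(\omega)^{d\ell^m}$ kills $\mathcal C^i(R_PA_m)$, and hence $H^i(M^0,R_PA_m)$. So the dimension of this space is at most $d\ell^m\sum_j\dim\ker(\omega-c_j)$.
\end{proof}

\section{End of the Proof}

\subsection{One Simple Root at a Time}

Let $\pi$ be as in Theorem \ref{main}, and let $\m$ be its residual character of $\T^w$. Let $A_{m,\m}$ be the corresponding direct summand of $A_m$. For $1\leq k\leq n$, let $P_k$ be the standard parabolic with Levi subgroup $M_k=\GL_k(F_w)\times(F_w^\times)^{n-k}$, the blocks being in this order. Thus $M_1=T$ is the diagonal torus and $M_n=G_w$. A subscript $\un$ denotes the summand on which $M_k/M_k^0$ acts unipotently modulo $\lambda$. Put
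$$Y_k(m)=\Hom_{M_k^0}(\St_{M_k},R_{P_k}A_{m,\m})_\un,\qquad Z_k(m)=Y_1(m)^{T\cap M_k^0}.$$
Note that $Y_1(m)=(R_{P_1}A_{m,\m})^{T^0}_\un$. Finally put
$$c_k=\sum_i(-1)^{k-1-i}\dim\mathcal C_i(R_{P_k}A_{0,\m})_\un.$$

\begin{lem}\label{asym}
Both $Y_k(m)$ and $Z_k(m)$ have dimension $c_k\ell^{md}+O(\ell^{m(d-2)})$.
\end{lem}

\begin{proof}
Write $M=M_k$ and $V=R_{P_k}A_{m,\m}$. By Lemma \ref{complex}(a), the complex $\mathcal C_\bullet(V)_\un$ has Euler characteristic $(-1)^{k-1}c_k\ell^{md}$. By Lemma \ref{complex}(c) and the main lemma, its homology in degrees less than $k-1$ has dimension $O(\ell^{m(d-2)})$. By \eqref{top}, its homology in degree $k-1$ is $Y_k(m)$. This proves the first assertion.

Let $Q\subset M$ be a standard parabolic with Levi subgroup $L$. Since $L$ surjects onto $M/M^0$, we have
$$\Hom_{M^0}(\Ind_Q\F,V)=\Hom_M(\Ind_Q\F[M/M^0],V)=(R_QV)^{L\cap M^0},$$
compatibly with the action of $M/M^0$. For the Borel subgroup, the unipotent part of this space is $Z_k(m)$, by transitivity of the functors $R$. If $Q$ corresponds to a single simple root, the space is contained in $H^0(L^0,R_PA_m)$ for a parabolic $P\subset G_w$ of type $2$. By the main lemma it then has dimension $O(\ell^{m(d-2)})$. By the definition of $\St_M$, the space $Y_k(m)$ is the kernel of a map from $Z_k(m)$ to the sum of these $k-1$ small spaces. This proves the second assertion.
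\end{proof}

\begin{prop}\label{positive}
$c_k>0$ for $1\leq k\leq n$.
\end{prop}

\begin{proof}
We start with $k=1$. Theorem \ref{general}(a) gives a $\pi'\equiv\pi$ of trivial weight with $\pi'_w$ an irreducible unramified principal series. It has a vector fixed by $U_mK^{\ell,w}$ for some $m$. We have $\pi'_w\equiv\one$, and by irreducibility we may reorder its Satake parameters freely. Hence $\pi'_w\simeq\Ind_{P_1}\chi$ for an unramified character $\chi:T\to1+\lambda$.

The $\OO$-valued functions in $\Ind_{P_1}\chi$ form a finitely generated $\OO[G_w]$-module, by \cite[Corollary 1.5]{DHKM} applied over a finite extension of $\Z_\ell$. Each generator is sent to an automorphic form with finitely many values. So we can scale the embedding to make it integral and nonzero modulo $\lambda$. We obtain a nonzero map $\Ind_{P_1}\F\to A_{m,\m}$, and so $Y_1(m)\neq0$ by adjunction. By Lemma \ref{complex}(a) we have $\dim Y_1(m)=c_1\ell^{md}$. Thus $c_1>0$.

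Now let $k<n$ and suppose that $c_k>0$. Let $t\in T$ be the value of the $k$th simple coroot at a uniformizer. The group $T\cap M_{k+1}^0$ is generated by $T\cap M_k^0$ and $t$. So $Z_{k+1}(m)$ is the kernel of $t-1$ on $Z_k(m)$. The operator $(t-1)^{c_1}$ kills $Y_1(m)^U=Y_1(0)$. By Lemma \ref{nil}, $(t-1)^{c_1d\ell^m}$ kills $Y_1(m)$. Therefore
$$\dim Z_{k+1}(m)\geq\frac{\dim Z_k(m)}{c_1d\,\ell^m}.$$
By Lemma \ref{asym} this reads
$$c_{k+1}\ell^{md}+O(\ell^{m(d-2)})\geq\frac{c_k}{c_1d}\,\ell^{m(d-1)}.$$
Letting $m\to\infty$, we conclude that $c_{k+1}>0$.
\end{proof}

\subsection{Proof of the Main Theorem}

For $K'_\ell\subset K_\ell$ and $\sigma$ as in Section 2, let $\cA(\sigma)$ be the union over all $J_w$ of the $\cA(K'_\ell J_wK^{\ell,w},\sigma)$. Using the building of $G_w$, define the counting function
$$\epsilon(K'_\ell,\sigma)=\sum_i(-1)^{n-1-i}\rk\mathcal C_i(\cA(\sigma)_\m)_\un.$$
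Proposition \ref{positive} says that $\epsilon(U,\F)=c_n>0$.

We compute $\epsilon$ in characteristic zero. For an irreducible unitary representation $\tau$ of $G_w$, the homology of $\mathcal C_\bullet(\tau)$ is dual to $H^*(G_w^0,\tau^\vee)$. We use Casselman's theorem \cite[Chapter XI]{BW}: an irreducible unitary representation of $\SL_n(F_w)$ has no cohomology unless it is trivial or Steinberg, and then its cohomology is a line in degree $0$ or $n-1$ respectively. Since $G_w^0/\SL_n(F_w)$ is compact, only the unramified twists of $\one$ and $\St$ contribute. So for any weight $\xi'$, \eqref{decomp} gives
\begin{equation}\label{euler}
\epsilon(K'_\ell,\xi')=N_{\St}+(-1)^{n-1}N_{\one}.
\end{equation}
Here $N_\St$ and $N_\one$ count the $\tilde\pi$ of weight $\xi'$ and residual character $\m$ for which $\tilde\pi_w$ is $\St\otimes\chi$, respectively $\chi$, with $\chi$ unramified and trivial modulo $\lambda$. Each $\tilde\pi$ is counted $m(\tilde\pi)\dim(\tilde\pi^{\infty,w})^{K'_\ell K^{\ell,w}}$ times. All these $\tilde\pi$ satisfy $\tilde\pi_w\equiv\one\equiv\pi_w$, so they are congruent to $\pi$. By strong approximation, those counted by $N_\one$ are characters which factor through the determinant.

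Take $K'_\ell=U_m$ and $\xi'=\xi$. The level $UK_wK^{\ell,w}$ is $\ell$-neat, so by Lemma \ref{count} the left side of \eqref{euler} is $c_n\ell^{md}\dim\xi$. On the other hand,
$$N_\one=O([\det U:\det U_m])=O(\ell^{m[F:\Q]}).$$
Hence $N_\St>0$ for large $m$. This proves the first assertion of Theorem \ref{main}.

In case (a), Lemma \ref{count} gives $\epsilon(K_\ell,\xi)=c_n\dim\xi/[K_\ell:U]>0$. Also $N_\one=0$, since $\pi$ is non-abelian. So $N_\St>0$ at level $K_\ell$.

It remains to prove (b). Let $Z$ be the center of $G$, and let $Z'$ be the finite group of elements of $K_\ell\cap Z_\ell$ of order prime to $\ell$. It acts on every $\xi_N$ by the same character $\eta$ as on $\xi$. Let $U'\subset U$ be open and normal in $K_\ell$, and extend $\eta$ trivially to $Z'U'$.

Let $g\in K_\ell\setminus Z'$ have finite order prime to $\ell$. By Weyl's formulas, $\tr\xi_N(g)=O(N^b)$, where $b$ is the number of positive roots of the centralizer of $g$, while $\dim\xi_N$ is a polynomial in $N$ of larger degree. So the Brauer character of $\xi_N$, divided by its degree, tends to that of $\Ind_{Z'U'}^{K_\ell}\eta$, divided by its degree. By Lemma \ref{count}, $\epsilon(K_\ell,-)$ is a linear function on the finite-dimensional space spanned by the Brauer characters. Hence
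$$\frac{\epsilon(K_\ell,\xi_N)}{\dim\xi_N}\longrightarrow\frac{\epsilon(Z'U',\eta)}{[K_\ell:Z'U']}.$$
At any finite level, $Z(\A^\infty)$ acts on the $\F$-valued forms through a finite quotient of $Z(F)\backslash Z(\A^\infty)$. By weak approximation, $Z(\A^{\infty,\ell,w})$ surjects onto this quotient, and it acts through $\T^w$. So $Z'$ acts on the $\m$-part by a single character. In other words, there is only one character of $Z'U'/U'$ for which the $\m$-part of the forms of level $Z'U'$ is nonzero. It must be $\eta$, because $\pi$ occurs in weight $\xi$ and level $K$. Therefore
$$\epsilon(Z'U',\eta)=\epsilon(U',\F)=c_n[U:U']>0.$$
So $\epsilon(K_\ell,\xi_N)>0$ for large $N$. As $\dim\xi_N>1$ we have $N_\one=0$, and \eqref{euler} gives $N_\St>0$. \qed

\medskip

\emph{Remarks}. (1) The proof shows that a positive proportion of the forms of weight $\xi$ and level $U_mI_wK^{\ell,w}$ are congruent to $\pi$ and Steinberg at $w$.

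(2) Twisting the action of $G_w$ by an unramified character does not affect the groups $M^0$. So the same proof applies when $\pi_w$ is congruent to any unramified character of $G_w$. In this form the hypothesis is also necessary, because $\St\otimes\chi$ and $\chi$ define the same character of $\T_w$.

(3) The congruences of \cite{So1} also involve the inverse limit of the centers of the integral Hecke algebras of $G_\ell$. In trivial weight this ring acts on all our spaces and commutes with $G(\A^\infty)$. It can then be adjoined to $\T^w$ with no change in the arguments.

\section{Applications}

\subsection{$\UU(n)$}

Let $q$ be the cardinality of the residue field at $w$. For $n=3$, the hypothesis of Theorem \ref{main} is that the Satake parameter is congruent to ${\rm diag}(q,1,q^{-1})$. From this, \cite{So1} and \cite{Fli} obtain a generic $\tilde\pi_w$ which may be unramified and is never square-integrable. Theorem \ref{main} gives the Steinberg representation.

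The hypothesis is easy to satisfy for all $n$. Say that a continuous $\bar\rho:{\rm Gal}(\bar E/E)\to\GL_n(\F)$ is attached to $\pi$ if, at almost all split places, the eigenvalues of Frobenius are the reductions of $q^{(n-1)/2}$ times the Satake parameters. See for example \cite{Gue} for the existence of $\bar\rho$.

\begin{cor}
Let $G$ be as in Theorem \ref{main}, and let $\pi$ be any automorphic representation to which some $\bar\rho$ is attached. For each $w$ in a set of places of positive density, $\pi$ is congruent to an automorphic representation of the same weight whose component at $w$ is a twist of the Steinberg representation.
\end{cor}

\begin{proof}
Almost every $w$ which splits completely in the extension of $E(\zeta_\ell)$ cut out by $\bar\rho$ satisfies $\pi_w\equiv\one\pmod\lambda$. Apply Chebotarev's theorem and Theorem \ref{main}.
\end{proof}

\subsection{$\GSp(4)$}

Let $G$ be an inner form of $\GSp(4)$ over $\Q$ with $G^{\rm der}(\mathbb R)$ compact. We use Schmidt's labels \cite{Sch} for the Iwahori-spherical representations. The generic ones are those of type I, IIa, IIIa, IVa, Va and VIa, and type I is the unramified principal series. The corresponding application in \cite{So1} assumes $\pi_q\equiv\one$ and cannot exclude type I.

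\begin{cor}
Let $\pi$ be of Saito--Kurokawa type, with $\pi^K\neq0$. For every prime $q\neq\ell$ at which $K$ is hyperspecial, there is a $\tilde\pi\equiv\pi\pmod\lambda$ of the same weight such that $\tilde\pi_q$ is of type IIa, IIIa, IVa, Va or VIa.
\end{cor}

\begin{proof}
The component $\pi_q$ is not generic, so Theorem \ref{general}(b) applies.
\end{proof}

\begin{thebibliography}{DHKM}
\small

\bibitem[ABFG]{ABFG} M. Abert, N. Bergeron, M. Fraczyk and D. Gaboriau, \emph{On homology torsion growth}, arXiv:2106.13051.

\bibitem[AT]{AT} C. Anastassiades and J. Thorne, \emph{Raising the level of automorphic representations of $\GL_{2n}$ of unitary type}, arXiv:1912.11267.

\bibitem[Bel]{Bel} J. Bella\"\i che, \emph{Congruences endoscopiques et repr\'esentations galoisiennes}, thesis, Orsay, 2002.

\bibitem[BG]{BG} J. Bella\"\i che and P. Graftieaux, \emph{Augmentation du niveau pour $\UU(3)$}, Amer. J. Math. 128 (2006).

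\bibitem[BM]{BM} D. Barbasch and A. Moy, \emph{Whittaker models with an Iwahori fixed vector}, Contemp. Math. 177 (1994).

\bibitem[Boy]{Boy} P. Boyer, \emph{$p$-stabilization in higher dimension}, arXiv:1809.01010.

\bibitem[BS]{BS} A. Borel and J.-P. Serre, \emph{Cohomologie d'immeubles et de groupes $S$-arithm\'etiques}, Topology 15 (1976).

\bibitem[BW]{BW} A. Borel and N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., Amer. Math. Soc., 2000.

\bibitem[BZ]{BZ} I. Bernstein and A. Zelevinsky, \emph{Induced representations of reductive $p$-adic groups I}, Ann. Sci. \'Ecole Norm. Sup. 10 (1977).

\bibitem[CE]{CE} F. Calegari and M. Emerton, \emph{Bounds for multiplicities of unitary representations of cohomological type in spaces of cusp forms}, Ann. of Math. 170 (2009).

\bibitem[CG]{CG} J. Cheeger and M. Gromov, \emph{$L_2$-cohomology and group cohomology}, Topology 25 (1986).

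\bibitem[ChS]{ChS} K. Y. Chan and G. Savin, \emph{A vanishing Ext-branching theorem for $(\GL_{n+1}(F),\GL_n(F))$}, Duke Math. J. 170 (2021).

\bibitem[CHT]{CHT} L. Clozel, M. Harris and R. Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES 108 (2008).

\bibitem[Clo]{Clo} L. Clozel, \emph{On Ribet's level-raising for $\UU(3)$}, Amer. J. Math. 122 (2000).

\bibitem[CS]{CS} W. Casselman and J. Shalika, \emph{The unramified principal series of $p$-adic groups II}, Compositio Math. 41 (1980).

\bibitem[Dat]{Dat} J.-F. Dat, \emph{Finitude pour les repr\'esentations lisses de groupes $p$-adiques}, J. Inst. Math. Jussieu 8 (2009).

\bibitem[DDMS]{DDMS} J. Dixon, M. du Sautoy, A. Mann and D. Segal, \emph{Analytic pro-$p$ groups}, 2nd ed., Cambridge Univ. Press, 1999.

\bibitem[DHKM]{DHKM} J.-F. Dat, D. Helm, R. Kurinczuk and G. Moss, \emph{Finiteness for Hecke algebras of $p$-adic groups}, J. Amer. Math. Soc. 37 (2024).

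\bibitem[Fli]{Fli} Y. Flicker, \emph{On level-raising congruences}, arXiv:0811.4094.

\bibitem[Gee]{Gee} T. Gee, \emph{Automorphic lifts of prescribed types}, Math. Ann. 350 (2011).

\bibitem[Gro]{Gro} B. Gross, \emph{Algebraic modular forms}, Israel J. Math. 113 (1999).

\bibitem[Gue]{Gue} L. Guerberoff, \emph{Modularity lifting theorems for Galois representations of unitary type}, Compos. Math. 147 (2011).

\bibitem[LvO]{LvO} H. Li and F. van Oystaeyen, \emph{Zariskian filtrations}, Kluwer, 1996.

\bibitem[NT]{NT} J. Newton and J. Thorne, \emph{Symmetric power functoriality for holomorphic modular forms}, Publ. Math. IH\'ES 134 (2021).

\bibitem[Rib]{Rib} K. Ribet, \emph{Congruence relations between modular forms}, Proc. ICM Warsaw 1983.

\bibitem[Sch]{Sch} R. Schmidt, \emph{Iwahori-spherical representations of $\GSp(4)$ and Siegel modular forms of degree 2 with square-free level}, J. Math. Soc. Japan 57 (2005).

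\bibitem[So1]{So1} C. Sorensen, \emph{A generalization of level-raising congruences for algebraic modular forms}, arXiv:math/0504332; Ann. Inst. Fourier 56 (2006).

\bibitem[So2]{So2} C. Sorensen, \emph{Level-raising for Saito--Kurokawa forms}, Compos. Math. 145 (2009).

\bibitem[ST]{ST} S. W. Shin and N. Templier, \emph{Sato--Tate theorem for families and low-lying zeros of automorphic $L$-functions}, Invent. Math. 203 (2016).

\bibitem[Tay]{Tay} R. Taylor, \emph{On Galois representations associated to Hilbert modular forms}, Invent. Math. 98 (1989).

\bibitem[Th1]{Th1} J. Thorne, \emph{Raising the level for $\GL_n$}, Forum Math. Sigma 2 (2014).

\bibitem[Th2]{Th2} J. Thorne, \emph{A $p$-adic approach to the existence of level-raising congruences}, arXiv:2212.03591.

\bibitem[Vig]{Vig} M.-F. Vign\'eras, \emph{Repr\'esentations $l$-modulaires d'un groupe r\'eductif $p$-adique avec $l\neq p$}, Birkh\"auser, 1996.

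\bibitem[Yan]{Yan} X. Yang, \emph{On Ihara's lemma for definite unitary groups}, arXiv:2504.07504.

\end{thebibliography}

\end{document}
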